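\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defn}[prop]{Definition}
\newtheorem{ass}[prop]{Assumption}
\newtheorem{ques}[prop]{Question}
\numberwithin{equation}{section}

\newcommand{\BE}{\mathbb{E}}
\newcommand{\BN}{\mathbb{N}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\si}{\sigma}
\newcommand{\gth}{\theta}
\newcommand{\ep}{\epsilon}
\newcommand{\slope}{\operatorname{sl}}

\begin{document}

\title[Random walks on discrete point processes]{A Sharp Central Limit Theorem for Random Walks on Discrete Point Processes}
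\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the walk on a stationary ergodic subset of $\BZ^d$ that jumps to the closest point in a uniformly chosen coordinate direction. Without any moment assumption, we prove that the quenched Central Limit Theorem holds if and only if an effective conductivity is finite, and that otherwise the walk is almost surely superdiffusive. If the gaps between points have a second moment, we prove the quenched invariance principle. Examples show that this moment condition is optimal, and that the Central Limit Theorem can hold without the invariance principle. The method also gives the quenched invariance principle, in every dimension, for ergodic random conductances that are integrable and have integrable inverses.
\end{abstract}

\section{Introduction}

\subsection{Background}

Random walks on discrete point processes were introduced by Rosenthal \cite{Ro10} and Berger and Rosenthal \cite{BR15}. These walks are reversible and their jumps are unbounded. The main result of \cite{Ro10} is a quenched Central Limit Theorem (CLT) for $d\ge2$, assuming that the gaps between neighboring points have a moment of order $2+\ep_0$. That paper ends with six conjectures, among them that a second moment is enough and that the CLT extends to an invariance principle. Kubota \cite{Ku13} proved the invariance principle for finitely dependent point processes. Under a second moment, the annealed invariance principle belongs to the general theory of \cite{KV86,DFGW89}; see also \cite{Fa20} for homogenization of the semigroup.

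A related question has been much studied for ergodic nearest neighbor conductances $c$ on $\BZ^d$. Suppose that $c\in L^p$ and $1/c\in L^q$. The quenched invariance principle is known for $p=q=1$ when $d\le2$ \cite{Bi11}. For $d\ge3$ it was proved for $1/p+1/q<2/d$ in \cite{ADS15} and for $1/p+1/q<2/(d-1)$ in \cite{BS20}. Long jumps are treated in \cite{BCKW21} under a condition of the first type, and periodic diffusions with $p=q=1$ in \cite{BM15}. Exponents below $1$ do not suffice \cite{BBT16}. To our knowledge the case $p=q=1$, $d\ge3$, has remained open; see the survey \cite{An25}.

The usual proofs need either heat kernel estimates or a corrector that is sublinear everywhere. Our proofs of convergence use neither. We bound the corrector only between good points, and we control the excursions away from those points by time reversal.

\subsection{The Model}

Let $\Om=\{0,1\}^{\BZ^d}$, with shifts $(\gth_x\om)(y)=\om(x+y)$. Put $\CP(\om)=\{x:\om(x)=1\}$, $\Om_0=\{\om:0\in\CP(\om)\}$ and $\CE=\{\pm e_1,\dots,\pm e_d\}$. Our standing hypothesis on the law $Q$ of $\om$ is that of \cite{Ro10}.

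\begin{ass}\label{ass}
The measure $Q$ is invariant and ergodic under each $\gth_{e_i}$, and $\rho:=Q(\Om_0)>0$.
\end{ass}

Let $P=Q(\,\cdot\,|\Om_0)$. For $e\in\CE$ define the gap and the induced shift by
\[
f_e(\om)=\min\{k\ge1:ke\in\CP(\om)\},\qquad \si_e\om=\gth_{f_e(\om)e}\om .
\]
Joining each $x\in\CP(\om)$ to the points $x+f_e(\gth_x\om)e$, $e\in\CE$, gives a $2d$-regular graph. We write $P_\om$ and $E_\om$ for the law and expectation of the simple random walk $(X_n)$ on this graph, started at $0$. The joint law $P(d\om)P_\om$ is denoted by $\BP$ and its expectation by $\BE$.

The graph need not be connected, as a random translate of $\{x_1+x_2\text{ even}\}$ shows. Let $\CC(\om)$ be the component of the origin.

\begin{defn}
A \emph{cocycle} is a measurable function $\Psi(x,\om)$, $x\in\CC(\om)$, such that almost surely
\[
\Psi(x+y,\om)=\Psi(x,\om)+\Psi(y,\gth_x\om)\qquad\text{for all }x,\,x+y\in\CC(\om).
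\]
Its gradient is $\nabla_e\Psi(\om)=\Psi(f_e(\om)e,\om)$, and its \emph{energy} is
\[
\|\Psi\|^2=\BE|\Psi(X_1,\om)|^2=\frac1d\sum_{i=1}^d\BE_P|\nabla_{e_i}\Psi|^2 .
\]
The \emph{slope} of a real cocycle with integrable gradient is $\slope(\Psi)=\rho\,(\BE_P\nabla_{e_i}\Psi)_{i=1}^d$. The \emph{effective conductivity} in direction $a\in\BR^d$ is
\[
\kappa(a)=\inf\{\|\Psi\|^2:\slope(\Psi)=a\}\in[0,\infty].
\]
\end{defn}

We often drop $\om$ from the notation, and we treat vector valued cocycles coordinatewise. Kac's formula gives $\BE_Pf_e=1/\rho$, so the cocycle $x\mapsto a\cdot x$ has slope $a$. This and Jensen's inequality yield
\begin{equation}\label{eq:bounds}
\frac{|a|^2}{d\rho^2}\le\kappa(a)\le\frac1d\sum_{i=1}^da_i^2\,\BE_P(f_{e_i}^2).
\end{equation}

Let $B_n(t)$, $t\ge0$, be the linear interpolation of the values $B_n(k/n)=X_k/\sqrt n$. We say that the \emph{quenched invariance principle} holds if, for almost every $\om$, the law of $B_n$ under $P_\om$ converges weakly in $C([0,\infty),\BR^d)$ to that of a Brownian motion with a deterministic, positive definite covariance matrix.

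\subsection{Main Results}\mbox{}

\medskip
(1) Central Limit Theorem. The first result decides, for every point process, whether the CLT holds.

\begin{thm}\label{thm:dich}
Under Assumption \ref{ass} alone, exactly one of the following holds.
\begin{enumerate}
\item[(i)] $\kappa(e_i)<\infty$ for all $i$. Then $\kappa(a)=a\cdot Da$ for a positive definite matrix $D$, and for $P$-almost every $\om$,
\[
X_n/\sqrt n\Longrightarrow N(0,D)\quad\text{under }P_\om .
\]
Moreover, the finite dimensional distributions of $B_n$ converge to those of Brownian motion with covariance $D$.
\item[(ii)] $\kappa(e_i)=\infty$ for some $i$. Then for $P$-almost every $\om$,
\[
\lim_{n\to\infty}P_\om(|X_n|\le A\sqrt n)=0\qquad\text{for every }A<\infty .
\]
\end{enumerate}
\end{thm}

In particular, tightness of $X_n/\sqrt n$ along a single subsequence already implies the quenched CLT.

\medskip
(2) Invariance Principle. The next theorem proves Conjectures 11.4 and 11.6 of \cite{Ro10} at the same time.

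\begin{thm}\label{thm:ip}
If $\BE_P(f_e^2)<\infty$ for all $e\in\CE$, then the quenched invariance principle holds with covariance $D$. More generally, it holds whenever there is an $\BR^d$-valued cocycle $\Psi$ of finite energy such that almost surely $\Psi(x,\om)=x+o(|x|)$ as $|x|\to\infty$.
\end{thm}

(3) Sharpness. Once the second moment is infinite, the size of the gaps no longer determines the behavior of the walk.

\begin{thm}\label{thm:ex}
Let $d\ge2$, and let $\mu$ be a probability measure on $\{1,2,\dots\}$ with $\mu(1)>0$, finite mean and infinite second moment. Each of the following occurs for some $Q$ satisfying Assumption \ref{ass}.
\begin{enumerate}
\item[(a)] The gap $f_{e_1}$ has law $\mu$ under $P$, the gaps $f_{e_2},\dots,f_{e_d}$ are geometric, and alternative (ii) holds.
\item[(b)] $P(f_e=k)\asymp\mu(k)$ for all $k\ge2$ and $e\in\CE$, and the quenched invariance principle holds.
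\item[(c)] Alternative (i) holds, but for almost every $\om$ the sequence $(B_n)$ is not tight under $P_\om$.
\end{enumerate}
\end{thm}

Parts (a) and (b) prove Conjectures 11.3 and 11.5 of \cite{Ro10}. Part (c), which does not involve $\mu$, shows that Theorem \ref{thm:dich}(i) cannot be strengthened to an invariance principle.

\medskip
(4) Recurrence and Transience. The same examples settle the remaining Conjectures 11.1 and 11.2.

\begin{thm}\label{thm:rec}
Let $d=2$. Under alternative (i) the walk is almost surely recurrent. Hence the tail condition $\sum_{k\ge N}kP(f_e=k)=O(1/N)$ of \cite{Ro10} is not necessary for recurrence. On the other hand, there is a $Q$ satisfying Assumption \ref{ass} for which the walk is almost surely transient.
\end{thm}

(5) Random Conductances. The proof of Theorem \ref{thm:ip} applies to other reversible walks.

\begin{thm}\label{thm:rcm}
In every dimension, the quenched invariance principle holds for the following discrete time walks.
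\begin{enumerate}
\item[(a)] The walk on $\BZ^d$ with transition probabilities proportional to conductances $c_{xy}=c_{yx}\ge0$, $x\ne y$, whose law $Q$ is stationary and ergodic under $\BZ^d$, provided that
\[
\BE_Q\sum_xc_{0x}|x|^2<\infty,\qquad \BE_Q(1/c_{0e})<\infty\quad(e\in\CE).
\]
\item[(b)] The walk on a point process satisfying Assumption \ref{ass} in which an edge of length $k$ has conductance $k^\alpha$, provided that $\BE_P(f_e^{2+\alpha}+f_e^{-\alpha})<\infty$ for all $e\in\CE$.
\end{enumerate}
\end{thm}

Part (a) contains the case $p=q=1$ discussed above. Part (b) concerns Question 11.7 of \cite{Ro10}; for $\alpha=-1$ its moment condition holds automatically.

\medskip
\textbf{Structure of the paper.} Sections 2 and 3 contain standard material on the environment process and the corrector. The two main estimates are Proposition \ref{prop:flat} and Lemma \ref{lem:exc}. They lead to the CLT in Section 5 and to the invariance principle in Section 6. Section 7 treats the superdiffusive case. Theorems \ref{thm:ex}, \ref{thm:rec} and \ref{thm:rcm} are proved in Sections 8, 9 and 10, and Section 11 lists what remains open. The letters $c$ and $C$ denote positive constants that may change from line to line.

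\section{The Environment Seen From The Walk}

We use the classical ergodic theorems freely; see \cite{Kr85}. Each $\si_e$ is invertible, preserves $P$ and is ergodic \cite[Section 2]{Ro10}. Put
\[
\om_n=\gth_{X_n}\om,\qquad \Lambda g(\om)=E_\om g(\om_1),\qquad T\big(\om,(X_n)_n\big)=\big(\om_1,(X_{n+1}-X_1)_n\big).
\]

\begin{lem}\label{lem:env}\mbox{}
\begin{enumerate}
\item[(a)] For every $n$, the pairs $(\om,(X_k)_{k\le n})$ and $(\om_n,(X_{n-k}-X_n)_{k\le n})$ have the same law under $\BP$.
\item[(b)] The map $T$ preserves $\BP$ and is ergodic.
\item[(c)] If $K:\Om_0\to[0,\infty)$ is measurable, then for almost every $\om$ the sequence $(K(\om_n))_n$ is tight under $P_\om$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) A sequence $0=x_0,\dots,x_n$ is a path in the graph of $\om$ exactly when $(x_{n-k}-x_n)_k$ is a path in the graph of $\gth_{x_n}\om$. Both paths then have probability $(2d)^{-n}$, and $Q$ is shift invariant.

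(b) Invariance follows from (a) and the Markov property. If $A$ is an invariant event, then $h(\om)=P_\om(A)$ satisfies $\Lambda h=h$, so $\BE(h(\om_1)-h(\om))^2=0$. Thus $h\circ\si_e=h$, and $h$ is constant. By martingale convergence $h(\om_n)\to\ind_A$, so $A$ is trivial.

(c) We use Rota's argument \cite{Rot62}. Let $g\ge0$ be bounded. By (a) and the Markov property, $\Lambda^ng(\om_n)=\BE[g(\om)|\om_n,\om_{n+1},\dots]$ is a reverse martingale. Its conditional expectation given $\om$ is $\Lambda^{2n}g(\om)$. Doob's inequality gives $\|\sup_n\Lambda^{2n}g\|_2\le2\|g\|_2$. Applying this to $\Lambda g$ as well, we get $\|\sup_n\Lambda^ng\|_2\le4\|g\|_2$. With $g=\ind_{\{K>m\}}$, it follows that $\sup_nP_\om(K(\om_n)>m)$ decreases to $0$ almost surely as $m\to\infty$.
\end{proof}

Let $G\subset\Om_0$ have positive probability and let $\tau=\min\{n\ge1:\om_n\in G\}$. By (b), the induced map $T^\tau$ preserves $\BP(\,\cdot\,|\om\in G)$, and Kac's formula holds:
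\begin{equation}\label{eq:kac}
\BE\Big[\ind_G(\om)\sum_{k<\tau}F\circ T^k\Big]=\BE F\qquad(F\ge0).
\end{equation}

\section{The Corrector}

The gradients of real cocycles of finite energy are exactly the fields in $L^2(P)^d$ whose sum along every closed path vanishes almost surely. They form a closed subspace. So these cocycles form a Hilbert space, on which $\slope$ is a continuous linear map. The range of this map is the subspace
\[
W=\{a\in\BR^d:\kappa(a)<\infty\},
\]
and alternative (i) says that $W=\BR^d$.

Suppose that $W=\BR^d$. Let $\Phi_a$ be the unique cocycle of slope $a$ that is orthogonal to the kernel of $\slope$. It is linear in $a$, and $\|\Phi_a\|^2=\kappa(a)$. Put
\[
\Phi=(\Phi_{e_1},\dots,\Phi_{e_d}),\qquad \chi(x)=\Phi(x)-x,\qquad M_n=\Phi(X_n),\qquad D=\BE[M_1M_1^{\mathsf T}].
\]
Then $a\cdot Da=\kappa(a)$, and $D$ is positive definite by \eqref{eq:bounds}. The corrector $\chi$ has an integrable gradient and slope zero. Its energy may be infinite.

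\begin{prop}\label{prop:mart}
If $W=\BR^d$, then for almost every $\om$ the sequence $(M_n)$ is a square integrable $P_\om$-martingale that satisfies the invariance principle with covariance $D$.
\end{prop}

\begin{proof}
For bounded $g$, the cocycle $g(\gth_x\om)-g(\om)$ has slope zero. By orthogonality and Lemma \ref{lem:env}(a),
\[
0=\BE[M_1(g(\om_1)-g(\om))]=-2\BE[M_1g(\om)].
\]
So $E_\om M_1=0$ almost surely. The cocycle identity now shows that $(M_n)$ is a martingale, whose increments are stationary and square integrable under $\BP$. By Lemma \ref{lem:env}(b), almost surely the averages of the conditional covariance matrices of the increments converge to $D$, and for each integer $m$
\[
\frac1n\sum_{k<n}E_{\om_k}\big[|M_1|^2;|M_1|>m\big]\longrightarrow\BE\big[|M_1|^2;|M_1|>m\big].
\]
Letting $m\to\infty$ gives Lindeberg's condition. By Fubini's theorem both facts hold $P_\om$-almost surely for almost every $\om$. They are the hypotheses of the martingale invariance principle \cite[Section 7.1]{EK86}.
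\end{proof}

\section{Sublinearity Between Good Points}

\begin{defn}
A cocycle $\psi$ is \emph{flat} if for every $\ep>0$ there is a finite measurable function $K\ge0$ such that, almost surely,
\begin{equation}\label{eq:flat}
|\psi(x,\om)|\le\ep|x|+K(\om)+K(\gth_x\om)
\end{equation}
for all $x$ at which $\psi$ is defined. It is \emph{flat along} a subgroup of $\BZ^d$ if this holds for $x$ in that subgroup.
\end{defn}

The choice of norm is immaterial. Inequality \eqref{eq:flat} is an analogue of the pointwise inequality for Sobolev functions in \cite{Ha96}. We prove it by induction on the dimension, a scheme used in \cite{BB07} for sublinearity on average.

\begin{lem}\label{lem:axes}
Let $\BZ^d$ act by measure preserving maps $\gth_x$ on a finite measure space, and let $\psi$ be a cocycle defined on all of $\BZ^d$. If $\psi$ is flat along each coordinate axis, then it is flat.
\end{lem}

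\begin{proof}
We use the $\ell^1$ norm. Suppose that $\psi$ is flat along $\BZ^\nu=\BZ e_1+\dots+\BZ e_\nu$, and put $e=e_{\nu+1}$. Fix $\ep>0$, and choose $K$ so that \eqref{eq:flat} holds on both $\BZ^\nu$ and $\BZ e$. Let $K^*(\om)$ be the least integer $m$ such that
\[
\#\{t\in\BZ:|t|\le n,\ K(\gth_{te}\om)>m\}\le\frac{2n+1}4\qquad\text{for all }n\ge0 .
\]
Taking $n=0$ shows that $K\le K^*$. By the maximal ergodic theorem, the measure of $\{K^*>m\}$ is at most a constant times that of $\{K>m\}$. So $K^*$ is almost everywhere finite.

Let $x=h+ke$ with $h\in\BZ^\nu$, and consider the $|k|+1$ integers $t$ between $0$ and $k$. Each of the inequalities
\[
K(\gth_{te}\om)\le K^*(\om),\qquad K(\gth_{h+te}\om)\le K^*(\gth_x\om)
\]
fails for at most $(2|k|+1)/4$ of them. Hence some $t$ satisfies both. Apply \eqref{eq:flat} to the three legs of the route $0\to te\to h+te\to x$. Their lengths add up to $|x|_1$, so
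\[
|\psi(x,\om)|\le\ep|x|_1+3K^*(\om)+3K^*(\gth_x\om).
\]
Thus $\psi$ is flat along $\BZ^{\nu+1}$.
\end{proof}

\begin{prop}\label{prop:flat}
Every cocycle $\eta$ on the point process with integrable gradient and slope zero is flat.
\end{prop}

\begin{proof}
We first show that the graph has boundedly many components. We claim that for $0\le\nu\le d$ there is $c_\nu>0$ such that, almost surely, $\CC$ has lower density at least $c_\nu$ along the boxes $[-n,n]^\nu\subset\BZ^\nu$. This is trivial for $\nu=0$. Assume it for $\nu$. Let $A\subset\Om_0$ be the event that the density in $[-n,n]^\nu$ is at least $c_\nu/2$ for all $n\ge m$, where $m$ is so large that $Q(A)\ge\rho/2$. The integers $t$ with $\gth_{te_{\nu+1}}\om\in A$ have density $Q(A)$, and for these $t$ the point $te_{\nu+1}$ lies in $\CC$. Summing over the corresponding slices of $[-n,n]^{\nu+1}$ gives the claim with $c_{\nu+1}=\rho c_\nu/4$. By stationarity every component has lower density at least $c_d$, so there are at most $1/c_d$ components.

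Consider the space of pairs $\hat\om=(\om,\CK)$, where $\CK$ is a component. Give it the measure $Q$ times counting measure. This measure is finite and invariant under $\gth_x\hat\om=(\gth_x\om,\CK-x)$. For $u,v\in\CK$ write $\eta[u,v]=\eta(v-u,\gth_u\om)$. Let $\pi(x)$ be the point of $\CK$ closest to $x$, with ties broken lexicographically. Then
\[
\psi(x,\hat\om)=\eta[\pi(0),\pi(x)]
\]
is a cocycle on all of $\BZ^d$.

Fix $e=e_i$. Let $w$ be the first vector, in a fixed enumeration of $\BZ^d$, for which the line $w+\BZ e$ meets $\CK$. Then $w$ is invariant under $\gth_e$, and all points of $\CP$ on this line belong to $\CK$. For $t\in\BZ$, let $y_t$ be the first point of $\CP$ on the ray $\{w+se:s\ge t\}$. We have
\[
|\psi(te)|\le|\eta[\pi(0),y_0]|+|\eta[y_0,y_t]|+|\eta[\pi(te),y_t]| .
\]
The first and last terms are the values of a single finite function at $\hat\om$ and at $\gth_{te}\hat\om$. The points $y_0$ and $y_t$ are at most $|t|$ edges apart on the line. Since $\BE_P\nabla_{\pm e}\eta=0$, Birkhoff's theorem for $\si_{\pm e}$ bounds the middle term by $\ep|t|$ plus a finite function of $\hat\om$.

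So $\psi$ is flat along each axis, and it is flat by Lemma \ref{lem:axes}. Restricting to the pairs $(\om,\CC(\om))$ with $\om\in\Om_0$, and to $x\in\CC(\om)$, proves the proposition.
\end{proof}

\section{Central Limit Theorem}

\begin{proof}[Proof of Theorem \ref{thm:dich}(i)]
By Proposition \ref{prop:flat} the corrector is flat. Fix $\ep\le1/2$ and a corresponding $K$. Since $|X_n|\le|M_n|+|\chi(X_n)|$, inequality \eqref{eq:flat} gives
\begin{equation}\label{eq:absorb}
|\chi(X_n)|\le2\ep|M_n|+2K(\om)+2K(\om_n).
\end{equation}
For almost every $\om$, the sequences $M_n/\sqrt n$ and $K(\om_n)$ are tight under $P_\om$, by Proposition \ref{prop:mart} and Lemma \ref{lem:env}(c). Letting $\ep\to0$ along a sequence, we conclude that $\chi(X_n)/\sqrt n\to0$ in $P_\om$-probability. Since $X_n=M_n-\chi(X_n)$, the result follows from Proposition \ref{prop:mart}.
\end{proof}

\section{Invariance Principle}

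Inequality \eqref{eq:absorb} controls the walk whenever it is in a set $\{K\le m\}$. Watching a walk only on a good set is a device used in \cite{Ma08,BP07}; a related time change appears in \cite{BM15}. The next lemma controls the rest of the path, for an arbitrary good set. Its proof applies the forward-backward martingale decomposition of \cite{LZ88} to a single excursion.

\begin{lem}\label{lem:exc}
Let $\eta$ be a real cocycle of finite energy. Let $G\subset\Om_0$ have positive probability, and let $\tau=\min\{n\ge1:\om_n\in G\}$. Then
\[
\BE\Big[\ind_G(\om)\max_{k\le\tau}\eta(X_k)^2\Big]\le25\,\|\eta\|^2 .
\]
\end{lem}

\begin{proof}
Write $\|Y\|_G^2=\BE[\ind_G(\om)Y^2]$ and $V(\om)=E_\om\eta(X_1)$. The process
\[
N_k=\eta(X_k)-\sum_{l<k}V(\om_l)
\]
is a martingale. Both $\BE N_1^2$ and $\BE_PV^2$ are at most $\|\eta\|^2$. By Doob's inequality and \eqref{eq:kac},
\[
\Big\|\max_{k\le\tau}|N_k|\Big\|_G^2\le4\,\BE\Big[\ind_G\sum_{k<\tau}(N_{k+1}-N_k)^2\Big]\le4\|\eta\|^2,
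\qquad
\Big\|\max_{k\le\tau}|V(\om_k)|\Big\|_G^2\le2\|\eta\|^2 .
\]

For each $n$, the event $\{\om\in G,\ \tau=n\}$ is preserved by the reversal in Lemma \ref{lem:env}(a). So on $\{\om\in G\}$ the reversed excursion has the same law as the excursion itself. Consequently
\[
\hat N_k=\eta(X_{\tau-k})-\eta(X_\tau)-\sum_{l<k}V(\om_{\tau-l}),\qquad0\le k\le\tau,
\]
satisfies $\|\max_{k\le\tau}|\hat N_k|\|_G\le2\|\eta\|$. Now $\hat N_\tau-\hat N_{\tau-k}=-\eta(X_k)-\sum_{l=1}^kV(\om_l)$, and therefore
\[
2\eta(X_k)=N_k-\hat N_\tau+\hat N_{\tau-k}+V(\om)-V(\om_k).
\]
Hence $\|\max_{k\le\tau}|\eta(X_k)|\|_G\le\frac12(2+4+2\sqrt2)\|\eta\|\le5\|\eta\|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ip}]
The first assertion is the case $\Psi(x)=x$ of the second. Let $t_ne$ be the $n$-th point of $\CP$ in direction $e$. By Birkhoff's theorem, $t_n/n\to1/\rho$ and $\Psi(t_ne)/n\to\BE_P\nabla_e\Psi$. So $\BE_P\nabla_e\Psi=e/\rho$, and the $i$-th coordinate of $\Psi$ has slope $e_i$. Thus $W=\BR^d$, and $\eta=\Psi-\Phi$ has finite energy and slope zero.

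Fix $\ep\le1/2$, and choose $K$ so that \eqref{eq:flat} holds for both $\chi$ and $\eta$. Let $G=\{K\le m\}$, with $m$ so large that $P(G)>0$. For $\om\in G$, let $0=\tau_0<\tau_1<\cdots$ be the times at which $\om_n\in G$. At such a time $k$, inequality \eqref{eq:absorb} gives $|X_k|\le2|M_k|+4m$, and so
\[
|\eta(X_k)|\le\ep|X_k|+2m\le2\ep|M_k|+4m .
\]
Put $\Delta_j=\max_{\tau_j\le k\le\tau_{j+1}}|\eta(X_k)-\eta(X_{\tau_j})|$. Since $\tau_j\ge j$,
\begin{equation}\label{eq:max}
\max_{k\le n}|\eta(X_k)|\le2\ep\max_{k\le n}|M_k|+4m+\max_{j\le n}\Delta_j .
\end{equation}

Under $\BP(\,\cdot\,|\om\in G)$ the variables $\Delta_j$ are identically distributed, and they are square integrable by Lemma \ref{lem:exc}. By the Borel--Cantelli lemma, $\max_{j\le n}\Delta_j=o(\sqrt n)$ almost surely. Hence this holds $P_\om$-almost surely for almost every $\om\in G$.

The sets $G$ exhaust $\Om_0$ as $m\to\infty$, and $n^{-1/2}\max_{k\le n}|M_k|$ is tight under $P_\om$. Letting $\ep\to0$ along a sequence in \eqref{eq:max}, we find that for almost every $\om$,
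\[
n^{-1/2}\max_{k\le n}|\Psi(X_k)-M_k|\longrightarrow0\quad\text{in $P_\om$-probability}.
\]
Finally, the hypothesis gives $|\Psi(x)-x|\le\ep|\Psi(x)|+C(\ep,\om)$ for every $\ep>0$. So the same convergence holds with $X_k$ in place of $\Psi(X_k)$, and Proposition \ref{prop:mart} completes the proof.
\end{proof}

\section{The Superdiffusive Case}

Assume that $W\ne\BR^d$, and fix a vector $b\ne0$ orthogonal to $W$. We show that every vague limit of the laws of $X_n/\sqrt n$ is invariant under translations in direction $b$, and hence vanishes. The argument is of the div-curl type familiar in homogenization.

Let $p_n(x,y)$ be the quenched transition probabilities. We use the bound
\begin{equation}\label{eq:hk}
p_n(x,y)\le Cn^{-d/2}\qquad(n\ge1,\ x,y\in\CP),
\end{equation}
which needs no moment assumption \cite[Claim 5.6]{Ro10}. Indeed, every coordinate line that meets a finite set $A\subset\CP$ contains an edge leaving $A$. By the Loomis--Whitney inequality at least $|A|^{(d-1)/d}$ edges leave $A$, and this implies \eqref{eq:hk} by \cite{Va85}.

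For $x\in\CP$ put
\[
R=\sqrt n,\qquad u_n(x)=\tfrac12\big(p_n(0,x)+p_{n+1}(0,x)\big),\qquad \delta_iu(x)=u\big(x+f_{e_i}(\gth_x\om)e_i\big)-u(x).
\]
All sums over $x$ in this section run over $\CP$. The transition operator is a self-adjoint contraction of $\ell^2(\CP)$, and $\lambda^{2k}(1+\lambda)^2(1-\lambda)\le2/(k+1)$ on $[-1,1]$. Also $\|p_m(0,\cdot)\|_2^2=p_{2m}(0,0)$. Taking $m=\lfloor n/2\rfloor$ and $k=n-m$, the spectral theorem and \eqref{eq:hk} give
\begin{equation}\label{eq:un}
u_n\le CR^{-d},\qquad\sum_{x,i}(\delta_iu_n(x))^2\le CR^{-d-2},\qquad\sum_i\sum_{|x|\le AR}|\delta_iu_n(x)|\le\frac{C_A}R .
\end{equation}
The last bound follows from the second by the Cauchy--Schwarz inequality.

\begin{lem}\label{lem:curl}
For every $\phi\in C_c^\infty(\BR^d)$, almost surely
$R\sum_{x,i}b_i\,\phi(x/R)\,\delta_iu_n(x)\to0$.
\end{lem}

\begin{proof}
For $J\in L^2(P)^d$ put $I_n(J)=R\sum_{x,i}\phi(x/R)J_i(\gth_x\om)\delta_iu_n(x)$. By \eqref{eq:un}, the Cauchy--Schwarz inequality and the spatial ergodic theorem,
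\begin{equation}\label{eq:In}
\limsup_n|I_n(J)|\le C_\phi\|J\|_2\quad\text{almost surely}.
\end{equation}

Let $0=z_0,z_1,\dots,z_m=0$ be a sequence whose steps are parallel to the axes, and let $A\subset\Om_0$ be an event on which it is a path in the graph. Let $i_k$ be the axis of the $k$-th step and $s_k=\pm1$ its sign. Let $w_k\in\{z_{k-1},z_k\}$ be the endpoint with the smaller $i_k$-th coordinate. We call
\[
J_i=\sum_{k:\,i_k=i}s_k\,\ind_A\circ\gth_{-w_k}\qquad(1\le i\le d)
\]
a \emph{cycle field}. Its inner product with $F\in L^2(P)^d$ is $\BE_P[\ind_A\sum_ks_kF_{i_k}\circ\gth_{w_k}]$. So the orthogonal complement of the cycle fields consists exactly of the gradients of cocycles of finite energy. The constant field $b$ is orthogonal to these gradients, since $b\perp W$. Hence it lies in the closed linear span of the cycle fields.

For a cycle field,
\[
I_n(J)=R\sum_y\ind_A(\gth_y\om)\sum_k\phi\Big(\frac{y+w_k}R\Big)\big(u_n(y+z_k)-u_n(y+z_{k-1})\big).
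\]
If we replace $\phi((y+w_k)/R)$ by $\phi(y/R)$, the inner sum vanishes. By the last bound in \eqref{eq:un}, the error made is $O(1/R)$. So $I_n(J)\to0$ on the linear span of the cycle fields, and \eqref{eq:In} gives $I_n(b)\to0$.
\end{proof}

\begin{lem}\label{lem:avg}
If $h\in L^1(P)$ has mean zero and $\phi\in C_c^\infty(\BR^d)$, then almost surely
$\sum_xu_n(x)\phi(x/R)h(\gth_x\om)\to0$.
\end{lem}

\begin{proof}
By \eqref{eq:un} and the spatial ergodic theorem, the upper limit of the absolute value is at most $C_\phi\|h\|_1$. Since $\si_{e_1}$ is ergodic, the functions $g\circ\si_{e_1}-g$ with $g$ bounded are dense among the mean zero functions in $L^1(P)$. For such a function, summation by parts bounds the sum by
\[
\|g\|_\infty\sum_x\Big(|\phi(x/R)|\,|\delta_1u_n(x)|+\|u_n\|_\infty\,|\delta_1[\phi(\cdot/R)](x)|\Big).
\]
The first part is $O(1/R)$ by \eqref{eq:un}. So is the second, because $\phi(\cdot/R)$ is nonzero on $O(R^{d-1})$ lines in direction $e_1$ and has bounded total variation on each.
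\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dich}(ii)]
Fix $\phi\in C_c^\infty(\BR^d)$ and write $\ell_i(x)=f_{-e_i}(\gth_x\om)$. Summation by parts in Lemma \ref{lem:curl} gives
\[
\sum_{x,i}b_i\,u_n(x)\,R\Big(\phi\Big(\frac xR\Big)-\phi\Big(\frac{x-\ell_i(x)e_i}R\Big)\Big)\longrightarrow0 .
\]
We may replace $R$ times the difference by $\ell_i(x)\partial_i\phi(x/R)$. Indeed, the terms with $\ell_i(x)\le m$ produce a total error $O(m^2/R)$. A term with $\ell_i(x)>m$ produces an error of at most $CR^{-d}\ell_i(x)$, and only if one endpoint of its edge lies in the support of $\phi(\cdot/R)$. By the ergodic theorem, the upper limit of the sum of these errors is at most $C\sum_i\BE_P[f_{e_i};f_{e_i}>m]$. This tends to $0$ as $m\to\infty$.

By Lemma \ref{lem:avg} we may then replace $\ell_i(x)$ by its mean $1/\rho$. Let $\nu_n$ be the probability measure with mass $u_n(x)$ at $x/R$. We have shown that almost surely
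\[
\int\sum_ib_i\,\partial_i\phi\;d\nu_n\longrightarrow0 .
\]
By separability this holds for all $\phi$ simultaneously. Every vague limit point of $(\nu_n)$ is therefore a finite measure invariant under translations by $\BR b$, so it is zero. Finally, $P_\om(|X_n|\le A\sqrt n)\le2\nu_n(\{|y|\le A\})\to0$.
\end{proof}

\section{Examples}

This section proves Theorem \ref{thm:ex}.

\subsection{Failure of the Central Limit Theorem}\label{sec:rows}

For $k\ge2$ with $\mu(k)>0$, put $n_k=\lceil\mu(k)^{-3}\rceil$ and $L_k=n_k^4$. Put $L_1=1$. A \emph{block of type $k$} consists of $L_k$ consecutive gaps of length $k$. We form a stationary subset of $\BZ$ by concatenating blocks of independent types, with type $k$ having probability proportional to $\mu(k)/L_k$.

Formally, the state of a site is a pair $(k,t)$, giving the type of its block and its position $0\le t<kL_k$ in the block. The site is occupied when $k$ divides $t$. The states form an irreducible Markov chain, which is aperiodic because $\mu(1)>0$. Its stationary law gives $(k,t)$ the mass $\rho\mu(k)/L_k$, where $1/\rho=\sum_kk\mu(k)$. In particular the chain is mixing.

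Place independent copies of this set on all lines parallel to $e_1$, which we call rows. The resulting measure $Q$ is mixing under each $\gth_{e_i}$. Under $P$, the gap $f_{e_1}$ has law $\mu$ and the gaps $f_{e_2},\dots,f_{e_d}$ are geometric.

\begin{proof}[Proof of Theorem \ref{thm:ex}(a)]
Suppose that $\Psi$ has finite energy and slope $e_1$. We work in the plane $\BZ e_1+\BZ e_2$. Any two adjacent columns are joined by an edge of length $1$, so the graph is connected in this plane. Let $\pi(x)$ be the first point of $\CP$ on the ray $\{x+te_2:t\ge0\}$. Define, $Q$-almost surely, a cocycle on the plane by $\psi(x)=\Psi(\pi(x)-\pi(0),\gth_{\pi(0)}\om)$. Put $H=\psi(e_1)$ and $U=\psi(e_2)$.

We have $U=\ind_{\Om_0}\nabla_{e_2}\Psi\in L^2(Q)$. Let $t_0\ge0$ be the first height at which both $t_0e_2$ and $t_0e_2+e_1$ are occupied. It has a geometric tail. Going up to that height, across, and down again gives
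\[
|H|\le\sum_{t\ge0}\ind_{\{t_0\ge t\}}Y\circ\gth_{te_2},\qquad Y=\ind_{\Om_0}|\nabla_{e_1}\Psi|+|U|+|U|\circ\gth_{e_1}\in L^2(Q).
\]
By H\"older's inequality, $H\in L^{3/2}(Q)$.

Let $A_k$ be the event that the segment $[0,e_1]$ lies in a gap of length $k$. Then $Q(A_k)=\rho k\mu(k)$ and $Q(A_k\triangle\gth_{e_1}A_k)\le2/L_k$. Summing $H$ along a gap gives
\begin{equation}\label{eq:HA}
\BE_Q[H;A_k]=\rho\,\BE_P[\nabla_{e_1}\Psi;f_{e_1}=k],
\end{equation}
and summing over $k$ gives $\BE_QH=1$.

The cocycle identity yields $H\circ\gth_{te_2}-H=\psi(te_2)\circ\gth_{e_1}-\psi(te_2)$. So for $k\ge2$ and $1\le t\le n_k$,
\[
\big|\BE_Q[H\circ\gth_{te_2}-H;A_k]\big|\le t\,\|U\|_{3/2}\,(2/L_k)^{1/3}\le Cn_k^{-1/3}.
\]
The rows are independent, so the variable $Z=n_k^{-1}\sum_{t=1}^{n_k}\ind_{A_k}\circ\gth_{-te_2}-Q(A_k)$ satisfies $\BE_Q|Z|^3\le\BE_QZ^2\le1/n_k$. Averaging the last display over $t$, we obtain
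\[
\big|\BE_Q[H;A_k]-Q(A_k)\big|\le Cn_k^{-1/3}+\|H\|_{3/2}\|Z\|_3\le C\mu(k).
\]
By \eqref{eq:HA}, $\BE_P[\nabla_{e_1}\Psi\,|\,f_{e_1}=k]\ge k-C$. Hence
\[
\BE_P(\nabla_{e_1}\Psi)^2\ge\sum_{k>C}(k-C)^2\mu(k)=\infty,
\]
a contradiction. So $\kappa(e_1)=\infty$.
\end{proof}

\subsection{Invariance principle with heavy tails}

The remaining two examples share one construction. Let $(Z_j)$ be an increasing sequence of boxes in $\BZ^d$ centered at $0$. Let $O_j\subset Z_j$, and let $\lambda_j\ge0$ satisfy
\begin{equation}\label{eq:thin}
2^d\sum_j\lambda_j|Z_j|\le\tfrac12 .
\end{equation}
Declare each pair $(j,z)$, $z\in\BZ^d$, to be a \emph{candidate}, independently and with probability $\lambda_j$. Its \emph{zone} is $z+Z_j$. A candidate $(j,z)$ is \emph{retained} if its zone meets the zone of no other candidate $(j',z')$ with $j'\ge j$. By \eqref{eq:thin}, a candidate is retained with probability at least $1/2$. The retained zones are disjoint.

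Let $\CP$ be the complement of the union of the sets $z+O_j$ over the retained pairs. This is a factor of an i.i.d.\ field, and $\rho\ge1/2$, so Assumption \ref{ass} holds. In both examples the retained pairs can be read off from $\CP$. Hence any function $g(x)$ defined from them in a translation covariant way gives a cocycle
\begin{equation}\label{eq:cob}
\Psi(x)=x+g(x)-g(0).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:ex}(b)]
For $k\ge2$ take
\[
O_k=\{1,\dots,k-1\}^d,\qquad Z_k=[-3k,3k]^d,\qquad\lambda_k=c\,\mu(k)k^{1-d}.
\]
Since $\mu$ has a finite mean, \eqref{eq:thin} holds for small $c$. The edges of length $k\ge2$ are those that cross a retained cube of index $k$. So $P(f_e=k)\asymp(k-1)^{d-1}\lambda_k\asymp\mu(k)$.

Fix a Lipschitz function $\zeta$ that equals $1$ on $[-1,1]^d$ and $0$ outside $[-2,2]^d$. In the zone of a retained pair $(k,z)$ put $g(x)=-(x-z)\zeta((x-z)/k)$. Elsewhere put $g=0$. The map $x+g(x)$ has bounded increments between lattice neighbors. It is also constant on $z+[0,k]^d$, which contains both endpoints of each edge that crosses the cube. So the cocycle \eqref{eq:cob} has a bounded gradient.

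Since $\sum_k\lambda_kk^d<\infty$, for each $A$ there are almost surely only finitely many candidates with $|z|\le Ak$. As $|g|\le Ck$ on a zone of index $k$, it follows that $g(x)=o(|x|)$. Theorem \ref{thm:ip} now applies.
\end{proof}

\subsection{Central Limit Theorem without invariance principle}

We use bundles of long parallel edges. Their right endpoints are packed together, which keeps the energy small. Their left endpoints are spread out, which makes them easy to hit.

For $j\ge1$ let $r=2^j$ and $m=r^{d-1}$, and let $R=R_j$ be a large integer. We usually omit the index $j$. Put
\[
(\gamma,w)=\begin{cases}(\log R,\ \lceil\sqrt R\,\rceil),&d=2,\\(1,\ 4r),&d\ge3,\end{cases}
\qquad \ell=\lceil R^{1-1/m}\rceil,\qquad\lambda=\frac\gamma{mR^2}.
\]
List the points of $\{0\}\times\{2,4,\dots,2r\}^{d-1}$ as $v_1,\dots,v_m$, and put $s_i=v_i-(R+i\ell)e_1$. Let $O_j$ consist of the lattice points strictly between $s_i$ and $v_i$, for $1\le i\le m$. Let $Z_j=[-3R,3R]\times[-2w,2w]^{d-1}$.

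Choose the $R_j$ successively, so large that $R_j>2R_{j-1}$ and
\[
R\ge(4r)^4,\quad\log R\ge m,\quad m\le\ell\le R/m,\quad2^d\lambda|Z_j|\le2^{-j-1},\quad\lambda m^3\ell^2\le2^{-j}.
\]
Then \eqref{eq:thin} holds. The long edges of the graph are the edges $\{z+s_i,z+v_i\}$ of the retained pairs. Every other edge has length $1$ or $2$.

\begin{proof}[Proof of Theorem \ref{thm:ex}(c)]
\emph{Step 1: alternative (i) holds.} There is a function $h_j$ on $\BZ^d$ that equals $1$ on $[-2r,2r]^d$, vanishes outside $[-w,w]^d$, and satisfies
\[
\sum_{x,i}\big(h_j(x+e_i)-h_j(x)\big)^2\le Cr^{d-2}/\gamma .
\]
To obtain it, interpolate linearly in $|x|_\infty$ if $d\ge3$, and linearly in $\log|x|_\infty$ if $d=2$. In the zone of a retained pair $(j,z)$ put $g(x)=-Rh_j(x-z)e_1$. Elsewhere put $g=0$. The increment of \eqref{eq:cob} along the $i$-th long edge is $i\ell e_1$. Adding the contributions of the short and the long edges gives
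\[
\|\Psi\|^2\le C+C\sum_j\lambda\big(R^2r^{d-2}/\gamma+m^3\ell^2\big)\le C+C\sum_j2^{-j}<\infty .
\]
The integrable function $\nabla_e\Psi-f_ee$ has the form $g_0\circ\si_e-g_0$, with $g_0$ finite. Its Birkhoff averages tend to zero in probability, so its mean is zero. Hence the $i$-th coordinate of $\Psi$ has slope $e_i$.

\emph{Step 2: long edges are hit.} Fix $j$ and put $\delta=R^{-2}$. Let $S\subset\Om_0$ be the event that $0=z+s_i$ for some $i$ and some retained pair $(j,z)$. Then $Q(S)\ge\lambda m/2=\gamma\delta/2$. Let $\tau=\min\{n\ge0:\om_n\in S\}$ and $u(\om)=E_\om(1+\delta)^{-\tau}$. The function $(1+\delta-\Lambda)u$ vanishes off $S$, and $u=1$ on $S$. Therefore
\[
\big(u,(1+\delta-\Lambda)u\big)_P=\big(1,(1+\delta-\Lambda)u\big)_P=\delta\,\BE_Pu .
\]

Put $\pi(x)=x$ for $x\in\CP$ and $\pi(x)=x+e_2$ otherwise. The removed points of a zone have even second coordinate relative to its center. So $\pi(x)\in\CP$, and if $x,y$ are lattice neighbors then $\pi(x)$ and $\pi(y)$ are joined by at most two short edges. Define $\bar u(\om)=u(\gth_{\pi(0)}\om)$ on $\Om$, and let $\Lambda_0F=\frac1{2d}\sum_{e\in\CE}F\circ\gth_e$. Comparing Dirichlet forms and using stationarity, we get
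\begin{equation}\label{eq:comp}
\big(\bar u,(1+\delta-\Lambda_0)\bar u\big)_Q\le C\big(u,(1+\delta-\Lambda)u\big)_P=C\delta\,\BE_Pu .
\end{equation}

Let $\Gamma(y)=\sum_{n\ge0}(1+\delta)^{-n-1}q_n(y)$, where $q_n$ is the law of simple random walk on $\BZ^d$ at time $n$. Then $\sum_y\Gamma(y)=1/\delta$. The Gaussian upper bound on $q_n$ gives $\Gamma(y)\le C\log(2+R/(1+|y|))$ if $d=2$, and $\Gamma(y)\le C/(1+|y|)$ if $d\ge3$. In both cases $\Gamma(0)\le C\gamma$, and $\Gamma(y)\le C\gamma/m$ for $|y|\ge\ell$. Since candidates are independent,
\begin{align*}
\big(\ind_S,(1+\delta-\Lambda_0)^{-1}\ind_S\big)_Q&=\sum_y\Gamma(y)\,Q(S\cap\gth_{-y}S)\\
&\le\frac{(\lambda m)^2}\delta+\lambda\sum_{i,i'}\Gamma(s_i-s_{i'})\le C\gamma^2\delta .
\end{align*}
Combine this with \eqref{eq:comp} through the Cauchy--Schwarz inequality:
\[
\tfrac14\gamma^2\delta^2\le Q(S)^2=(\bar u,\ind_S)_Q^2\le C\gamma^2\delta^2\,\BE_Pu .
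\]
So $\BE_Pu\ge c$. It follows that $\BP(\tau\le AR^2)\ge c/2$ for some integer $A$, where $c$ and $A$ do not depend on $j$.

\emph{Step 3: tightness fails.} From $S$ the walk takes a long edge with probability $1/(2d)$. Therefore
\[
\inf_j\BP\Big(\max_{k\le AR_j^2+1}|X_k-X_{k-1}|\ge R_j\Big)>0 .
\]
Let $E$ be the set of $\om$ for which $n^{-1/2}\max_{k\le n}|X_k-X_{k-1}|\to0$ in $P_\om$-probability. The last display and dominated convergence show that $P(E)<1$. Conditioning on the first step shows that $\si_eE\subset E$, so $P(E)=0$ by ergodicity. Tightness of $(B_n)$ under $P_\om$ would imply $\om\in E$.
\end{proof}

\section{Transience and Recurrence}

\begin{proof}[Proof of Theorem \ref{thm:rec}]
Under alternative (i), the Cauchy--Schwarz inequality and the CLT give, for large $n$,
\[
p_{2n}(0,0)=\sum_xp_n(0,x)^2\ge\frac{P_\om(|X_n|\le\sqrt n)^2}{Cn}\ge\frac cn .
\]
So the walk is recurrent. Theorem \ref{thm:ex}(b) with $\mu(k)\asymp k^{-5/2}$ gives a recurrent example that violates the tail condition.

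For transience, take the process of Section \ref{sec:rows} with $\mu(4^n)=\frac45\,5^{-n}$, $n\ge0$. Its graph is connected. Divide the upper half plane into consecutive horizontal strips, the $n$-th of which has $6^n$ rows. For $0\le a<4^n$, call a row \emph{$(n,a)$-fast} if its sites $a,a+4^n,\dots,a+8^{n+1}$ are consecutive points of $\CP$. For $n\ge1$ we have $L_{4^n}\ge5^{12n}$, so a row is $(n,a)$-fast with probability at least $\rho\mu(4^n)/2$. The probability that for some $a$ the $n$-th strip has no such row is at most $4^n\exp(-c(6/5)^n)$. Hence almost surely there is $n_0$ such that, for all $n\ge n_0$ and all $a$, the $n$-th strip contains an $(n,a)$-fast row.

Fix such an environment. Choose $Y_{n_0}$ uniformly among the integers in $[0,8^{n_0})$. Given $Y_n$, choose $Y_{n+1}$ uniformly among the integers in $[0,8^{n+1})$ congruent to $Y_n$ modulo $4^n$. Then each $Y_n$ is uniform on $[0,8^n)$. Define a random path as follows. In the $n$-th strip it goes up column $Y_n$ to the lowest $(n,Y_n\bmod4^n)$-fast row, follows that row to column $Y_{n+1}$, and continues upward. We start it where it reaches its first fast row. It is then an infinite self-avoiding path in the graph.

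The path uses at most $6^n$ vertical unit segments that start in the $n$-th strip, and any given one has probability at most $2\cdot8^{-n}$ of being used. At most $8^{n+1}$ horizontal edges of that strip can be used, each with probability at most $4^{-n}$. Every vertical edge is a union of unit segments, so
\[
\sum_{\text{edges}}\operatorname{Prob}(\text{the edge is used})^2\le\sum_n\big(2(6/8)^n+8^{n+1}16^{-n}\big)<\infty .
\]
Averaging the path thus gives a unit flow of finite energy from a finite set to infinity. A connected graph that carries such a flow is transient \cite[Section 2.5]{LP16}.
\end{proof}

\section{Random Conductances}

\begin{proof}[Proof of Theorem \ref{thm:rcm}]
Proposition \ref{prop:mart}, Lemma \ref{lem:exc} and the proof of Theorem \ref{thm:ip} with $\Psi(x)=x$ use only the following properties.
\begin{enumerate}
\item The conclusions of Lemma \ref{lem:env}(a) and (b) hold, and $\BE|X_1|^2<\infty$.
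\item The cocycles with $\|\Psi\|^2=\BE\Psi(X_1)^2<\infty$ form a Hilbert space, on which the slope is continuous and linear. The cocycle $a\cdot x$ has slope $a$, and $g\circ\gth_x-g$ has slope zero for bounded $g$.
\item Cocycles of finite energy and slope zero are flat.
\end{enumerate}
Continuity of the slope gives $|a|\le C\|\Phi_a\|$, so $D$ is positive definite. In both models we define $\BP$ by weighting the law of the environment with the total conductance at the origin. This weight is positive and integrable, so the null sets do not change. Property (1) then follows from detailed balance, as in Section 2, and from the moment assumptions.

(a) Here cocycles are defined on all of $\BZ^d$, and we put $\slope(\Psi)=(\BE_Q\Psi(e_i))_i$. The Cauchy--Schwarz inequality gives
\[
\BE_Q|\Psi(e)|\le\big(\BE_Qc_{0e}^{-1}\big)^{1/2}\big(\BE_Qc_{0e}\Psi(e)^2\big)^{1/2}\le C\|\Psi\| .
\]
So the slope is continuous, and a Cauchy sequence of cocycles converges in $L^1(Q)$ at every site. Completeness follows by Fatou's lemma. This proves (2).

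For (3), let $\Psi$ have slope zero and let $e\in\CE$. By Birkhoff's theorem, $\Psi(ne)/n$ converges almost surely to a limit of mean zero. For every $y$,
\[
\Psi(ne)\circ\gth_y-\Psi(ne)=\Psi(y)\circ\gth_{ne}-\Psi(y),
\]
and the right side is tight in $n$. So the limit is invariant under all shifts, and it vanishes by ergodicity. Hence $\Psi$ is flat along each axis, and Lemma \ref{lem:axes} gives (3).

(b) Keep the slope of Section 1, computed with the unweighted measure $P$. Then
\[
\BE_P|\nabla_e\Psi|\le\big(\BE_Pf_e^{-\alpha}\big)^{1/2}\big(\BE_Pf_e^\alpha(\nabla_e\Psi)^2\big)^{1/2}\le C\|\Psi\| .
\]
This gives (2) as before, and (3) follows from Proposition \ref{prop:flat}.
\end{proof}

\section{Some Questions}

Theorem \ref{thm:dich} characterizes the CLT. For the invariance principle we have only the sufficient condition of Theorem \ref{thm:ip}, and Theorem \ref{thm:ex}(c) shows that finiteness of $\kappa$ is not enough.

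\begin{ques}
Is the existence of a cocycle as in Theorem \ref{thm:ip} necessary for the quenched invariance principle?
\end{ques}

Under alternative (ii), some directions may still have finite conductivity. Our bound on the corrector involves the full norm $|X_n|$, so it does not decide the following.

\begin{ques}
Suppose that $W\ne\BR^d$ and $a\in W$. Does $a\cdot X_n/\sqrt n$ converge to $N(0,\kappa(a))$?
\end{ques}

\end{document}
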